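\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{condn}[theorem]{Condition}
\newtheorem{qn}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{eg}[theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\Gamma}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\SSS}{\mathcal{S}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\Hull}{\operatorname{Hull}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\bX}{\overline{X}}

\title[Drilled fibers and undecidable membership]{Drilled fibers and undecidable membership in bundles over graphs}
\author{Claude}
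\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a bundle over a finite graph of rank at least two, whose fiber is a closed hyperbolic surface or a finite graph of rank at least two. We prove that, whatever the monodromy, its fundamental group has a finitely generated subgroup with undecidable membership problem. The same holds for every surface bundle over a surface with hyperbolic base and fiber. The proof drills a finite cover of the fiber, assembles the pieces into a quasiconvex wall in a subbundle, and applies theorems of Wise and Groves-Manning to obtain a monodromy-invariant free quotient of a finite index subgroup of the fiber group.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec-intro}

Mihailova \cite{mihailova} showed that $F_2\times F_2$ has a finitely generated subgroup $M$ with \emph{undecidable membership problem}: no algorithm decides whether a word in the generators of the ambient group represents an element of $M$. Her group is the fundamental group of a trivial bundle over a graph. On the other hand, Friedl-Wilton \cite{fw} proved that membership is decidable in 3-manifold groups, and hence for all surface bundles over the circle. These two theorems leave the following open:

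\begin{qn}\label{qn-main}
Let $1\to H\to G\to F_n\to 1$ be exact, where $n\geq 2$ and $H$ is a finitely generated non-abelian free group or a closed hyperbolic surface group. For which monodromies $F_n\to\Out(H)$ is membership in finitely generated subgroups of $G$ decidable?
\end{qn}

If the monodromy is not injective, then $G$ contains $F_2\times F_2$ and Mihailova's theorem applies. Kazachkov \cite{kazachkov} recently proved undecidability for the right-angled Artin groups on cycles of length at least five, with applications to mapping class groups. Both results require $\Z\oplus\Z$ subgroups, so they say nothing when $G$ is hyperbolic. Rips \cite{rips} constructed hyperbolic groups with undecidable membership, but his construction builds a new group and does not apply to a given one. On the related question of subgroup separability, Sun \cite{sun} treated amalgams of hyperbolic 3-manifold groups along geometrically finite subgroups. In Question~\ref{qn-main} the amalgamating subgroup is the fiber.

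We show that the answer to Question~\ref{qn-main} is: for none. The main theorem of this paper is more general (see Section~\ref{sec-mainproof}).

\begin{theorem}\label{thm-main}
Let $1\to H\to G\to Q\to 1$ be exact, where $G$ is finitely generated, $H$ is a non-elementary torsion-free hyperbolic group, and $Q$ contains $F_2$. For every finitely presented group $P$, there exist finitely generated subgroups $M\leq G_0\leq G$ and an epimorphism $G_0\to P\times P$ under which $M$ is the preimage of the diagonal.

In particular, $G$ has a finitely generated subgroup that has undecidable membership problem and is not separable.
\end{theorem}

Together with \cite{fw}, this gives a dichotomy for surface bundles over graphs.

\begin{cor}\label{cor-bundles}
Let $E$ be a bundle whose fiber is a closed hyperbolic surface.
\begin{enumerate}
\item If the base is a finite connected graph, then membership in finitely generated subgroups of $\pi_1(E)$ is decidable if and only if the graph has rank at most one.
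\item If the base is a closed hyperbolic surface, then $\pi_1(E)$ has a finitely generated subgroup with undecidable membership problem.
\end{enumerate}
\end{cor}

To run Mihailova's argument in a twisted product, we need part of the monodromy to act trivially on a free quotient of the fiber group. More precisely:

\begin{defn}\label{def-ifq}
Let $G=H\rtimes Q$ with $Q$ a non-abelian free group. An \emph{invariant free quotient} consists of
\begin{enumerate}
\item a finite index subgroup $H'\leq H$ and an epimorphism $\rho:H'\to F_2$,
\item a subgroup $Q'\leq G$ that normalizes $H'$ and projects isomorphically onto a non-abelian subgroup of $Q$,
\end{enumerate}
such that $\rho(tht^{-1})=\rho(h)$ for all $h\in H'$ and $t\in Q'$.
\end{defn}

Most of our work lies in proving that these always exist (see Section~\ref{sec-ifq}).

\begin{theorem}\label{thm-ifq}
Let $H$ be a finitely generated non-abelian free group or a closed orientable hyperbolic surface group. Then $H\rtimes Q$ has an invariant free quotient for every action of a non-abelian free group $Q$ on $H$.
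\end{theorem}

The proof shares an ingredient with work of Mj-Nag \cite{mjnag}. The fiber of a hyperbolic bundle is distorted, but once curves are drilled out of it the remaining pieces are quasiconvex, and Wise's hierarchy theorem \cite{wise} becomes available. Mj-Nag use this to cubulate the drilled bundle, which has a different fundamental group. We need a conclusion about the original group. We drill a \emph{finite cover} of the fiber along two curves, one from each end of a long path in the base, and attach the holes to vertical annuli. The cover is chosen so that pieces lying over different paths diverge from one another. The result is a quasiconvex wall in a subbundle, and that subbundle is virtually special (Theorem~\ref{thm-cub}).

Joining subsurfaces of fibers by annuli goes back to Cooper-Long-Reid \cite{clr}. Dufour \cite{dufour} and Hagen-Wise \cite{hagenwise} used constructions of this kind to cubulate mapping tori. Over graphs, Manning-Mj-Sageev \cite{mms} built embedded walls for special monodromies. We borrow their terms `tread' and `riser', and our reduction to a single wall parallels their appendix. The vertical paths of Section~\ref{sec-prel} come from Mitra's ladders \cite{mitra-ct,mitra-trees}. The case division in Section~\ref{sec-ifq} follows the one in \cite{kvw}. Finally, Proposition~\ref{prop-equalizer} is a non-abelian version of the openness argument of Bieri-Neumann-Strebel \cite{bns}, as applied to free-by-free groups by Kropholler-Walsh \cite{kw}.

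\section{Bundles, cuts, vertical paths}\label{sec-prel}

Let $S$ be a closed oriented hyperbolic surface, or a rose with at least two petals of length one. Let $H=\pi_1(S)$ and let $Y$ be the universal cover of $S$. In Sections~\ref{sec-prel}--\ref{sec-cub}, $Q$ is free on $t_1,t_2$, and $\G=H\rtimes Q$ satisfies the following.

\begin{condn}\label{cond}
The group $H\rtimes Q'$ is hyperbolic for every finitely generated $Q'\leq Q$. Every finitely generated infinite index subgroup of $H$ is quasiconvex in $\G$.
\end{condn}

\begin{theorem}\label{thm-schottky}
Let $\phi_1,\phi_2\in\Out(H)$ be independent pseudo-Anosov mapping classes, or independent atoroidal fully irreducible outer automorphisms. Let $t_j$ act by a representative of $\phi_j^m$. For large $m$, the group $\G$ satisfies Condition~\ref{cond}.
\end{theorem}

For surfaces, hyperbolicity is due to Mosher and Farb-Mosher \cite{mosher,fm}, and quasiconvexity to Dowdall-Kent-Leininger \cite[Theorem 1.3]{dkl}. For free groups, see \cite{bfh,dt-hyp} and \cite{dt-cs,mjrafi} respectively. The hyperbolicity theorems apply to every finitely generated $Q'\leq Q$, since $Q'$ is undistorted in $Q$ and so inherits convex cocompactness.

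\subsection{Cuts and pieces}
Let $\alpha\subset S$ be a non-separating simple closed geodesic, or the midpoint of a petal. Fix an elevation $c\subset Y$ of $\alpha$. Its stabilizer $C$ is infinite cyclic or trivial, and its set $\partial c$ of ideal endpoints has two elements or none. Fix $h_0\in H$ whose axis $\ell\subset Y$ crosses $c$, and a point $o\in\ell$ not lying over $\alpha$.

Our model for the universal cover of the bundle is the space $X$ obtained from $\G\times_HY=\bigsqcup_{q\in Q}Y_q$ by joining $\gamma o$ to $\gamma t_jo$ with a unit interval, for all $\gamma\in\G$ and $j=1,2$. It is a proper hyperbolic geodesic space with a geometric $\G$-action, and we denote its metric by $d$. There is a 1-Lipschitz map from $X$ to the Cayley tree $\TT$ of $Q$ sending the \emph{fiber} $Y_q$ to $q$. Subsets of $Y_q$ have \emph{level} $q$, and $Y$ is the fiber over the identity. The fibers are uniformly properly embedded in $X$. Since $H$ acts geometrically on each of them, we identify every $\partial Y_q$ with $\partial H$.

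A \emph{cut} is a $\G$-translate of $c$. A \emph{piece} is a component of the complement of the cuts in a fiber, i.e.\ an elevation of the drilled fiber $S\setminus\alpha$. By Condition~\ref{cond}, \emph{cuts and pieces are uniformly quasiconvex in $X$}. A cut divides its fiber into two half-spaces. Their limit sets in $\partial H$ are the two \emph{sides} of the cut.

Let $\bX=X\cup\partial X$, a compact metrizable space. We regard $\partial c$ also as a subset of $\partial X$, and put $X_c=\bX\setminus\partial c$. The group $C$ acts freely, properly and cocompactly on $X_c$ and on $\partial H\setminus\partial c$.

We say that $Z\subset X$ is \emph{$B$-between} $Z'$ and $Z''$ if every geodesic from $Z'\cap X$ to $Z''\cap X$ passes within $B$ of $Z$. We record two standard facts.

\begin{lemma}\label{lem-between}
Let $Z',Z''$ be disjoint closed subsets of $X_c$. If $Z'$ is compact, or if both are $C$-invariant, then $c$ is $B$-between them for some $B$.
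\end{lemma}

\begin{proof}
In the first case, $Z'$ and $Z''\cup\partial c$ are disjoint compact subsets of $\bX$, so all geodesics between them meet a fixed ball. In the second, apply this to a compact set whose $C$-translates make up $Z'$.
\end{proof}

\begin{lemma}\label{lem-chain}
Given $B$, there exist $B',D>0$ such that the following holds. Let $Z_0$ be a cut or a point, and let $Z_1,\dots,Z_n$ be cuts. Suppose that $d(Z_{i-1},Z_i)\geq D$ for all $i$, and that $Z_i$ is $B$-between $Z_{i-1}$ and $Z_{i+1}$ for $0<i<n$. Then for all $x_0\in Z_0$ and $x_n\in Z_n$,
\begin{enumerate}
\item $[x_0,x_n]$ is within Hausdorff distance $B'$ of a broken geodesic with vertices $x_i\in Z_i$,
\item $d(x_0,x_n)\geq d(x_0,Z_1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $0<i<n$, let $x_i$ be a point of $Z_i$ nearest to $x_{i-1}$. The geodesic $[x_{i-1},x_{i+1}]$ passes within $B$ of the quasiconvex set $Z_i$, so it passes uniformly close to $x_i$. Hence the Gromov products at the $x_i$ are bounded in terms of $B$. For large $D$, both conclusions follow from the local-to-global principle for broken geodesics.
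\end{proof}

\subsection{Vertical paths}
For a closed set $A\subset\partial H$ with at least two points, let $\Hull_q(A)$ be the closed 1-neighborhood of its convex hull, both taken in $Y_q$. Every point of $Y_q$ is within 1 of all three edges of some ideal triangle. So if $A,A^*$ are the sides of a cut $b$, of any level, then
\[
Y_q=\Hull_q(A)\cup\Hull_q(A^*).
\]
We call $\Hull_q(A)\cap\Hull_q(A^*)$ the \emph{seam} of $b$ in $Y_q$. Any path in $Y_q$ that meets both hulls meets the seam. In the fiber containing $b$, the seam contains $b$ and lies within 1 of it.

If $A,O$ are disjoint and their hulls in $Y_q$ are at least 1 apart, we call the shortest segment of $Y_q$ joining these hulls their \emph{bridge}. Since $Y_q$ is CAT($-1$), every segment joining the two hulls passes uniformly close to both ends of the bridge.

\begin{lemma}\label{lem-flow}
There exists $L$ such that for all adjacent $q,q'\in\TT$,
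\begin{enumerate}
\item each point of $\Hull_q(A)$ is within $L$ of $\Hull_{q'}(A)$,
\item each point of the seam of a cut in $Y_q$ is within $L$ of its seam in $Y_{q'}$,
\item if $A,O$ have a bridge in both fibers, each point of one bridge is within $L$ of the other.
\end{enumerate}
\end{lemma}

\begin{proof}
There is an $H$-equivariant quasi-isometry $f:Y_q\to Y_{q'}$ with uniform constants that moves points a uniformly bounded distance in $X$. It induces the identity on $\partial H$, so (1) follows from the Morse lemma. If $x$ is in the seam, then $f(x)$ is close to both hulls. A short path through $f(x)$ joining them meets the seam, which gives (2). The image of a bridge is a uniform quasigeodesic with ends near the two hulls. So it contains the other bridge in a bounded neighborhood, and (3) follows by symmetry.
\end{proof}

\begin{defn}
A \emph{vertical path} is a finite or infinite sequence of points $x_i\in Y_{q_i}$, where $q_0,q_1,\dots$ is a geodesic edge path in $\TT$ and $d(x_i,x_{i+1})\leq L$. A single point of a fiber counts as a vertical path.
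\end{defn}

Vertical paths are uniform quasigeodesics in $X$. By Lemma~\ref{lem-flow}, from any point of a hull, seam or bridge we can \emph{flow} along a vertical path that stays in the corresponding hulls, seams or bridges, as long as these are defined. We also note:
\begin{itemize}
\item[$(*)$] If a vertical path has a point within $R$ of $o$ and a point $x\in Y$, then $d(x,o)\leq(L+1)R$.
\end{itemize}

For $s\in\{t_1^{\pm1},t_2^{\pm1}\}$, consider the vertical paths that start in $Y$ within 1 of $c$ and run over $1,s,s^2,\dots$. Let $V_s$ be their union, and let $\Lambda_s\subset\partial X$ be the set of endpoints of the infinite ones. By \cite{mitra-ct}, the inclusion $Y\to X$ extends continuously to an $H$-equivariant Cannon-Thurston map $\iota:Y\cup\partial H\to\bX$.

\begin{lemma}\label{lem-boundary}
\begin{enumerate}
\item No nontrivial element of $H$ fixes the endpoint of a vertical ray.
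\item The four sets $\Lambda_s$ are disjoint, closed, $C$-invariant subsets of $X_c$. The accumulation points of $V_s$ in $\partial X$ lie in $\Lambda_s\cup\partial c$.
\item $\iota^{-1}(\partial c)=\partial c$.
\item Let $\eta\in\partial H$ and let $\NN$ be a neighborhood of $\iota(\eta)$ in $\bX$. If $O$ is a small enough closed neighborhood of $\eta$, then $\Hull_q(O)\subset\NN$ for all $q\in Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Asymptotic quasigeodesic rays have projections to $\TT$ at finite Hausdorff distance. Axes of elements of $H$ have bounded projection. This proves (1), and shows that the $\Lambda_s$ are disjoint from each other and from $\partial c$. The rays defining $\Lambda_s$ that start in a compact set have a compact set of endpoints, so $\Lambda_s$ is closed in $X_c$. If points of $V_s$ converge in $\partial X$, and the paths containing them start in a bounded set, the limit lies in $\Lambda_s$. If instead the starting points tend to infinity, the paths leave every ball by $(*)$, and the limit lies in $\partial c$. This proves (2).

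For (3), suppose that $\eta\notin\partial c$ and $\iota(\eta)\in\partial c$. Then $\iota$ is constant on $C\eta$, whose closure contains both points of $\partial c$. This is impossible, as these points are distinct in $\partial X$.

For (4), flow $x\in\Hull_q(O)$ within the hulls of $O$ to a point $x'\in Y$. For small $O$, the point $x'$ is close to $\iota(\eta)$ and far from $o$. By $(*)$ the whole path is far from $o$. Hence $x$ is close to $x'$ in $\bX$, uniformly in $x$ and $q$.
\end{proof}

\begin{defn}
Two cuts are \emph{unlinked} if they have sides $A$ and $A'$ with $A\cap A'=\emptyset$ and $A\cup A'\neq\partial H$. These sides are then unique, and each is called the \emph{far side} of its cut as seen from the other cut. Two cuts are \emph{$R$-remote} if no vertical path starts within $R$ of one and ends within $R$ of the other.
\end{defn}

\begin{lemma}\label{lem-remote}
If $b,b'$ are $R$-remote with $R\geq1$, then $d(b,b')\geq R$ and $b,b'$ are unlinked.
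\end{lemma}

\begin{proof}
One-point paths give the first claim. If $b$ met the seam of $b'$, flowing in the seams of $b'$ would contradict remoteness. Now work in the fiber containing $b$. In the surface case, $b$ is at distance at least 1 from the geodesic with the endpoints of $b'$. In the tree case, the point $b$ is at distance more than 1 from the convex hull of a side of $b'$, so this side is properly contained in a side of $b$. In both cases the cuts are unlinked.
\end{proof}

\section{Drilling the fiber}\label{sec-drill}

Fix $s\in\{t_1^{\pm1},t_2^{\pm1}\}$. In this section we write `level $n$' for level $s^n$, and similarly $Y_n$ and $\Hull_n$. Limits in $N$, and the phrase `almost all $N$', refer to a fixed non-principal ultrafilter. A cut of level $\pm N$ is uniformly quasiconvex and at distance at least $N$ from $o$. Its diameter in $\bX$ thus tends to zero, and any sequence of such cuts has a limit in $\partial X$.

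\subsection{Shields}
We first show that any direction away from $\Lambda_s$ can be screened off from $c$ by a cut of high level that lies close to $\Lambda_s$. We call such a cut a \emph{shield}.

\begin{prop}\label{prop-shield}
Every $\eta\in\partial H$ with $\iota(\eta)\notin\Lambda_s\cup\partial c$ has a closed neighborhood $O$ with the following property. Let $U$ be a neighborhood of $\Lambda_s$ in $X_c$, and let $E\subset\partial X$ be a finite union of $C$-orbits. Then for almost all $N$ there exist a cut $b_N$ of level $N$ and $\gamma_N\in\G$ with $\gamma_Nb_N=c$, such that
\begin{enumerate}
\item $b_N$ and $c$ are unlinked, and $O$ lies in the far side of $b_N$,
\item $\lim b_N\in U$ and $\lim\gamma_Nc\in\Lambda_{s^{-1}}$,
\item these two limits lie in distinct $C$-orbits outside $E$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $A$ be the side of $c$ not containing $\eta$. By Lemma~\ref{lem-boundary}, $\iota(\eta)$ has a closed neighborhood $\NN$ missing $\Lambda_s\cup\partial c$ and the 1-neighborhood of $V_s$. Choose $O$ disjoint from $A$ with all its hulls in $\NN$. The seam of $c$ in $Y_n$ lies in $V_s$ for $n\geq0$. A segment from $\Hull_n(O)$ to $\Hull_n(A)$ meets this seam, so it has length at least 1. Thus $A,O$ have a bridge $\beta_n\subset Y_n$ for every $n\geq0$. Every point of $\beta_N$ flows to the fixed compact segment $\beta_0$.

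\smallskip
\noindent{\bf The bridge runs along cuts and pieces for bounded length:}
Fix $r\geq0$ and let $Z\subset Y_N$ be a cut or a piece. Suppose that $z,z'\in\beta_N$ lie within $r$ of $Z$. We claim that their distance is bounded independently of $Z$ and of large $N$.

Flow $z,z'$ to $\beta_0$, and complete the two vertical paths to a quadrilateral using geodesics. The geodesic $[z,z']$ stays near $Z\subset Y_N$ by quasiconvexity, and the opposite geodesic stays near $\beta_0$. Choose a large constant $k$, depending on $r$. For large $N$, the point of level $N-k$ on the first vertical path is far from both geodesics. By thinness it is close to the second vertical path. Hence $d(z,z')$ is bounded, and so is the distance from $z$ to $z'$ in $Y_N$.

\smallskip
\noindent{\bf Choosing the first limit:}
Let $y_N\in\Hull_N(A)$ and $y_N'\in\Hull_N(O)$ be the ends of $\beta_N$, with limits $\omega$ and $\omega'$. The point $y_N$ lies in the seam of $c$, so $\omega\in\Lambda_s\cup\partial c$. Since $y_N$ flows to $\beta_0$, the point $\omega$ is the endpoint of a vertical ray, and so $\omega\in\Lambda_s$. Since $\omega'\in\NN$, we have $\omega\neq\omega'$.

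Fix a metric $\bar d$ on $\bX$. For $0<\epsilon<\bar d(\omega,\omega')$ and almost all $N$, connectedness gives $z_N\in\beta_N$ with $\bar d(z_N,\omega)=\epsilon$. Different values of $\epsilon$ give different limits, and $E$ is countable. We may therefore fix $\epsilon$ so that $\omega^+=\lim z_N\in U\setminus E$. The distance from $z_N$ to both ends of $\beta_N$ tends to infinity.

Let $m$ exceed the number of $C$-orbits in $E\cup C\omega^+$. By the claim, applied to pieces, there are distinct cuts $b_N^1,\dots,b_N^m$ crossing $\beta_N$ within bounded distance of $z_N$. They all have limit $\omega^+$. If one of them met $\Hull_N(A)$ or $\Hull_N(O)$, then by convexity it would pass uniformly close to an end of $\beta_N$, contrary to the claim. So each separates the two hulls, and satisfies (1).

\smallskip
\noindent{\bf Choosing the second limit:}
Choose $\gamma_N'\in\G$ taking $b_N^1$ to $c$, and taking $b_N^1\cap\beta_N$ into a fixed compact set. For almost all $N$ we have $\gamma_N'b_N^i=h_ic$, with $h_i\in H$ independent of $N$. Put $\omega^-=\lim\gamma_N'c$. Flow $b_N^i\cap\beta_N$ to $\beta_0$ and apply $h_i^{-1}\gamma_N'$. The resulting vertical path starts in a bounded subset of $c$, runs over $1,s^{-1},\dots,s^{-N}$, and ends at bounded distance from $h_i^{-1}\gamma_N'c$. Hence $h_i^{-1}\omega^-\in\Lambda_{s^{-1}}$.

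The cosets $h_iC$ are distinct, and $\omega^-$ has trivial stabilizer in $H$ by Lemma~\ref{lem-boundary}(1). So the $m$ points $h_i^{-1}\omega^-$ lie in distinct $C$-orbits. Choose $i$ with $h_i^{-1}\omega^-\notin E\cup C\omega^+$, and set $b_N=b_N^i$ and $\gamma_N=h_i^{-1}\gamma_N'$.
\end{proof}

\subsection{Drilled covers}

\begin{defn}\label{def-drilling}
A \emph{drilling} of length $N$ in direction $s$ is a family $\CC=Kc\cup Kb_*$ of pairwise unlinked cuts, where $b_*$ has level $N$, and $K$ is a finite index subgroup of $H$ containing the stabilizers of $c$ and $b_*$.
\end{defn}

A cut lying between two given members of $\CC$ separates two fixed convex subsets of its fiber, so there are only finitely many such cuts in $\CC$. Hence $\CC$ is the edge set of a dual tree $\DD$ \cite{dunwoody79}. We call the vertices of $\DD$ \emph{treads}, and say that an edge \emph{borders} its two vertices. When $S$ is a surface, $\CC$ describes disjoint lifts of $\alpha$ and $s^N(\alpha)$ to the finite cover corresponding to $K$. The treads are the elevations of the components left after drilling out these two curves.

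The group $K$ acts cocompactly on $\DD$ with cyclic edge stabilizers, so tread stabilizers are finitely generated. They have infinite index, since an element of $K$ whose axis crosses $c$ translates in $\DD$. By Condition~\ref{cond}, \emph{tread stabilizers are quasiconvex in $\G$}.

The following is the main technical result of the paper. It says that, seen from any cut bordering it, a tread can be made to point along the path from $1$ to $s^N$.

\begin{prop}\label{prop-drill}
Let $U^\pm$ be $C$-invariant open neighborhoods of $\Lambda_{s^{\pm1}}$ in $X_c$, and let $D>0$. There exist $N$ and a drilling of length $N$ in direction $s$ with the following property. If distinct cuts $b=\gamma c$ and $b'$ border a common tread, then
\begin{enumerate}
\item $d(b,b')\geq D$,
\item $b'\subset\gamma U^+$ if $b$ has level $0$, and $b'\subset\gamma U^-$ if $b$ has level $N$.
\end{enumerate}
\end{prop}

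\begin{proof}
\noindent{\bf Step 1: Finitely many shields.}
Choose $C$-invariant open neighborhoods $U_0^\pm$ of $\Lambda_{s^{\pm1}}$ whose closures in $X_c$ lie in $U^\pm$. The sets
\[
\{\eta\in\partial H\setminus\partial c:\ \iota(\eta)\notin U_0^\pm\}
\]
are $C$-cocompact, and we may take them to be non-empty. Cover each by the $C$-translates of the interiors of finitely many neighborhoods given by Proposition~\ref{prop-shield}, applied with $s^{\pm1}$. List all these neighborhoods as $O_1,\dots,O_k$, each with its sign. Applying the proposition to them in turn gives shields $b_i=b_{i,N}$ of level $\pm N$, whose $2k$ limit points lie in distinct $C$-orbits. For each $i$, one of the two limits lies in $U^+$ and the other in $U^-$.

Let $A_i$ be the side of $c$ disjoint from $O_i$, and let $\sigma_i\subset Y$ be a segment from $\Hull_0(A_i)$ to $\Hull_0(O_i)$. Fix $R\geq\max(D,1)$, independent of $N$, such that
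\begin{enumerate}
\item[(a)] each $\sigma_i$ lies within $R$ of $c$,
\item[(b)] every vertical path from $X\setminus U^\pm$ to $U_0^\pm$ has a point within $R$ of $c$,
\item[(c)] if $x\in\Hull_0(A)\setminus U_0^\pm$ and $d(x,c)>R$, then $A$ meets $gO_i$ for some $g\in C$ and some $O_i$ of sign $\pm$.
\end{enumerate}
Here (b) comes from Lemma~\ref{lem-between}. If (c) failed for every $R$, then after translating by $C$ we would get counterexamples $x$ converging to some $\eta\in\partial H\setminus\partial c$. By continuity and Lemma~\ref{lem-boundary}(3), $\iota(\eta)\notin U_0^\pm$. So $\eta$ is interior to some $gO_i$. But hulls of sets missing $gO_i$ do not accumulate at $\eta$, a contradiction.

\smallskip
\noindent{\bf Step 2: Shielding the shields.}
Let $\GG$ be the graph whose vertices are all cuts of levels $0$ and $N$. Its edges are the $H$-translates of $\{c,b_i\}$ for $O_i$ of sign $+$, and of $\{s^Nc,s^Nb_i\}$ for $O_i$ of sign $-$. Adjacent cuts are unlinked and at least $N$ apart.

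Let $b=\gamma c$ be a vertex. Then $\gamma^{-1}$ carries the neighbors of $b$ to the $C$-translates of $k$ cuts, which converge to $k$ of the limit points from Step 1. These limits lie in $U^+$ if $b$ has level $0$, and in $U^-$ if $b$ has level $N$. Choose compact neighborhoods of the limit points, inside $U^+$ or $U^-$ accordingly, whose $C$-translates are all disjoint. Lemma~\ref{lem-between} now gives $B$ such that, for almost all $N$,
\begin{enumerate}
\item[(d)] every vertex of $\GG$ is $B$-between any two of its neighbors,
\item[(e)] conclusion (2) holds whenever $b,b'$ are adjacent in $\GG$.
\end{enumerate}

We claim that, for almost all $N$, distinct non-adjacent vertices of a component of $\GG$ are $R$-remote. Join them by a shortest path $Z_0,\dots,Z_n$, where $n\geq2$. Lemma~\ref{lem-chain} applies by (d). A vertical path from the $R$-neighborhood of $Z_0$ to that of $Z_n$ would therefore pass within $R_1$ of $Z_2$, with $R_1$ independent of $N$. As $Z_0$ and $Z_2$ have the same level, it would do so after at most $R+R_1$ steps. Then $d(Z_0,Z_2)\leq(L+1)(R+R_1)$. But $d(Z_0,Z_2)\geq N$ by Lemma~\ref{lem-chain}(2). This proves the claim. Fix $N\geq D$ for which (d), (e) and the claim hold.

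\smallskip
\noindent{\bf Step 3: Passing to a finite cover.}
Let $\CC_0$ be the component of $\GG$ containing $c$, and let $b_*$ be a neighbor of $c$. Let $K_0$ be the stabilizer of $\CC_0$ in $H$. Since $H$ is transitive on the cuts of each level, the vertex set of $\CC_0$ is $K_0c\cup K_0b_*$. Also $K_0$ contains the stabilizers of $c$ and $b_*$. It acts cocompactly on a connected graph with cyclic vertex stabilizers, so it is finitely generated.

A vertex of $\GG$ that is not $R$-remote from $c$ lies at bounded distance from $c$. So there are finitely many such vertices modulo $C$. The same holds for $b_*$ and its stabilizer. Write representatives of those outside $\CC_0$ as $hc$ or $hb_*$, with $h\in H\setminus K_0$. Finitely generated subgroups of $H$ are separable \cite{hall,scott}. Hence some finite index subgroup $K\geq K_0$ of $H$ contains none of these finitely many $h$.

Put $\CC=Kc\cup Kb_*$. Any two distinct members of $\CC$ are now adjacent in $\GG$ or $R$-remote. By Lemma~\ref{lem-remote}, $\CC$ is a drilling and satisfies (1). It contains all $\GG$-neighbors of its members.

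\smallskip
\noindent{\bf Step 4: Checking (2).}
By symmetry we may take $b=c$. By (e), we may assume that $b'$ is not adjacent to $c$ in $\GG$, so it is $R$-remote from $c$. Let $A$ be the far side of $b'$ as seen from $c$. Suppose that some $x'\in b'$ lies outside $U^+$. Flow $x'$ within the hulls of $A$ to a point $x\in\Hull_0(A)$. By remoteness, this path stays more than $R$ away from $c$. So $x\notin U_0^+$ by (b), and $A$ meets some $gO_i$ of sign $+$ by (c).

Thus the far sides of the distinct cuts $b',gb_i\in\CC$, as seen from $c$, intersect. So one of these edges separates the other from $c$ in $\DD$. As $b'$ and $c$ border a common tread, it is $b'$ that separates $gb_i$ from $c$. Hence one side of $b'$ contains $gO_i$ and the other contains $A_i$. The segment $g\sigma_i$ then meets the seam of $b'$. By (a), flowing in the seams of $b'$ contradicts remoteness.
\end{proof}

\section{Cubulation}\label{sec-cub}

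By \emph{virtually special} we mean virtually the fundamental group of a compact special cube complex \cite{hw}. The aim of this section is to prove:

\begin{theorem}\label{thm-cub}
Let $\G$ satisfy Condition~\ref{cond}. There exist $N_1,N_2\geq1$ such that $H\rtimes\langle t_1^{N_1},t_2^{N_2}\rangle$ is virtually special.
\end{theorem}

\subsection{Assembling a wall}
Recall the axis $\ell$ of $h_0$. Its closure in $\bX$ is a compact subset of $X_c$ missing every $\Lambda_s$. Choose $C$-invariant open neighborhoods $U_s$ of the four sets $\Lambda_s$, whose closures in $X_c$ are disjoint from each other and from that of $\ell$. By Lemma~\ref{lem-between}, there is $B$ such that $c$ is $B$-between any two of these five sets. Let $D$ be given by Lemma~\ref{lem-chain}.

For $j=1,2$, apply Proposition~\ref{prop-drill} with $s=t_j$, $U^\pm=U_{t_j^{\pm1}}$ and this $D$. Let $\CC_j$ be the resulting drilling, with length $N_j$ and subgroup $K_j$. Put
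\[
Q'=\langle t_1^{N_1},t_2^{N_2}\rangle,\qquad \G'=H\rtimes Q',
\]
and let $\TT'$ be the Cayley tree of $Q'$. The stabilizer of $\CC_j$ in $\G'$ is $K_j$. So finitely many $\G'$-translates of the drillings lie over each edge $[q,q']$ of $\TT'$, and they partition the cuts of levels $q$ and $q'$. Each cut with level in $Q'$ thus belongs to exactly four translates, one for each direction.

A \emph{riser} is a cut with level in $Q'$, together with a choice of side. Let $\SSS$ be the graph whose vertices are the risers and the treads of all the translated drillings. We join each riser to the four treads that it borders on its chosen side. The group $\G'$ acts on $\SSS$ with finitely many orbits of edges. Let $\WW$ be a component of $\SSS$ containing a riser with cut $c$, and let $W$ be its stabilizer. Then $W$ has finitely many orbits of edges in $\WW$.

\begin{lemma}\label{lem-wall}
\begin{enumerate}
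\item Distinct risers of $\WW$ are at least $D$ apart.
\item $W$ is quasiconvex in $\G'$.
\item The only riser of $\WW$ meeting $\ell$ is $c$. The distance from $x\in\ell$ to the risers of $\WW$ tends to infinity with $d(x,c)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $b_0,\dots,b_n$ be the risers on a shortest path in $\WW$. At an interior riser $b_i=\gamma c$, the path uses treads in two different directions $s\neq s'$. By Proposition~\ref{prop-drill}, $b_{i-1}\subset\gamma U_s$ and $b_{i+1}\subset\gamma U_{s'}$, and consecutive risers are at least $D$ apart. So Lemma~\ref{lem-chain} applies, and gives (1).

The union of the cuts bordering a tread is cocompact under the tread stabilizer. It is therefore quasiconvex in $X$, uniformly over the finitely many orbits of treads. By Lemma~\ref{lem-chain}(1), the union of all risers of $\WW$ is quasiconvex. As $W$ acts cocompactly on this union, $W$ is finitely generated and undistorted in $\G$, hence in $\G'$. This gives (2).

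Finally, let $b_0=c$, $n\geq1$ and $x\in\ell$. If $d(x,c)<D$, then $x\notin b_n$ by (1). Otherwise Lemma~\ref{lem-chain} applies to $\{x\},b_0,\dots,b_n$ and gives $d(x,b_n)\geq d(x,c)$. This gives (3).
\end{proof}

Recall that a subgroup $W_0\leq\G'$ has \emph{codimension one} if $\G'$ can be partitioned into two $W_0$-invariant sets, each consisting of infinitely many $W_0$-orbits, which are joined by only finitely many $W_0$-orbits of edges in a Cayley graph.

\begin{lemma}\label{lem-codim}
A subgroup $W_0\leq W$ of index at most two has codimension one in $\G'$.
\end{lemma}

\begin{proof}
Write elements of $\G'$ as $hq$, with $h\in H$ and $q\in Q'$. Right multiplication by $Q'$ does not change $h$, and $\G'$ acts on the left on $H=\G'/Q'$. A cut of level $q$ partitions $H$ according to the half-space containing $hqo$, and this assignment is equivariant. For a tread $\tau$, define $r_\tau:H\to\Z/2$ by
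\[
r_\tau(h)=1+\#\{b\text{ bordering }\tau:\ h\text{ is on the side of }b\text{ facing away from }\tau\}.
\]
At most one cut of each level contributes.

Fix $h$, and orient each edge of the dual tree of $\CC_j$ towards $h$. An edge other than $c$ that points away from $c$ separates $hqo$, in its fiber $Y_q$, from the convex hull of a side of $c$. Only finitely many cuts do so. Thus all but finitely many treads have exactly one outgoing edge, and these satisfy $r_\tau(h)=0$. Since $K_j$ has finite index in $H$, there are finitely many $K_j$-orbits of pairs $(\tau,h)$ with $r_\tau(h)=1$. So the support of each $r_\tau$ is finite modulo the stabilizer of $\tau$.

We claim that there is a function $f:\G'\to\Z/2$ such that
\begin{enumerate}
\item[(i)] $f(hq)+f(h'q)$ is the number of risers of $\WW$ of level $q$ separating $h$ from $h'$,
\item[(ii)] for every edge $[q,q']$ of $\TT'$, $f(hq)+f(hq')=\sum_\tau r_\tau(h)$, summed over the treads of $\WW$ lying over $[q,q']$.
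\end{enumerate}
Both counts are finite, and (i) defines $f$ on each coset $Hq$ up to a constant. Now $r_\tau(h)+r_\tau(h')$ counts the cuts bordering $\tau$ that separate $h$ from $h'$. Also, each riser of $\WW$ of level $q$ or $q'$ is joined to exactly one tread over $[q,q']$. So the two sides of (ii) differ by a constant independent of $h$. As $\TT'$ is a tree, the constants in (i) can be chosen so that (ii) holds.

The function $f$ is unique up to adding a constant. Hence it is invariant under a subgroup $W_0\leq W$ of index at most two. Generate $\G'$ by $t_1^{N_1},t_2^{N_2}$ and finitely many elements of $H$. An edge across which $f$ changes either lies near a riser of $\WW$, or comes from the support of $r_\tau$ for a tread $\tau$ of $\WW$. Such edges form finitely many $W_0$-orbits. Finally, Lemma~\ref{lem-wall}(3) shows that $f(h_0^n)\neq f(h_0^{-n})$ for all large $n$, and that $d(h_0^{\pm n}o,Wo)\to\infty$. So both level sets of $f$ consist of infinitely many $W_0$-orbits.
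\end{proof}

\subsection{From one wall to virtual specialness}
We shall use the following theorems.

\begin{theorem}[{Wise \cite[Theorem 13.3]{wise}}]\label{thm-wise}
A hyperbolic group that splits as a finite graph of virtually special groups with quasiconvex edge groups is virtually special.
\end{theorem}

\begin{theorem}[{Groves-Manning \cite[Theorems A and D]{gm}}]\label{thm-gm}
Let a hyperbolic group act cocompactly on a CAT(0) cube complex with quasiconvex hyperplane stabilizers. Then the cell stabilizers are quasiconvex. If they are virtually special, so is the group.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm-cub}]
Apply Sageev's construction \cite{sageev95,sageev97} to the quasiconvex codimension one subgroup $W_0$. It gives a cocompact action of $\G'$, with unbounded orbits, on a CAT(0) cube complex whose hyperplane stabilizers are commensurable to conjugates of $W_0$. Let $J$ be a cell stabilizer. It has infinite index, and it is quasiconvex by Theorem~\ref{thm-gm}. The normal subgroup $H$ has full limit set in $\partial\G'$, so $J\cap H$ has infinite index in $H$.

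The finitely presented group $J$ acts on $\TT'$ with all stabilizers equal to $J\cap H$. Resolving this action by tracks in a finite presentation complex \cite{dunwoody85} splits $J$ as a finite graph of finitely generated subgroups of $J\cap H$. These are free. By Condition~\ref{cond} they are undistorted in $\G$, hence quasiconvex in $J$. So $J$ is virtually special by Theorem~\ref{thm-wise}, and $\G'$ is virtually special by Theorem~\ref{thm-gm}.
\end{proof}

\section{Invariant free quotients}\label{sec-ifq}

We now let a non-abelian free group $Q$ act arbitrarily on $H$, and put $G=H\rtimes Q$. To find an invariant free quotient, we may replace $Q$ by a non-abelian subgroup. We may also replace $H$ by a $Q$-invariant finite index subgroup or a $Q$-equivariant quotient. In the last case, $H'$ and $\rho$ pull back, and the free group $Q'$ lifts.

\begin{lemma}\label{lem-criteria}
Let $H$ be as in Theorem~\ref{thm-ifq}. Then $G$ has an invariant free quotient in each of the following cases:
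\begin{enumerate}
\item $Q\to\Out(H)$ is not injective.
\item $G$ acts on a tree $T$ without inversions, and $T/H'$ is a finite graph of rank at least two for some finite index subgroup $H'\leq H$.
\item $Q$ contains a pair $\phi_1,\phi_2$ as in Theorem~\ref{thm-schottky}.
\end{enumerate}
\end{lemma}

\begin{proof}
In case (1), the kernel is a non-abelian free group, and it lifts to a subgroup of $G$ centralizing $H$. Any epimorphism $H\to F_2$ will do.

In the other cases we find $G'\leq G$ with non-abelian image in $Q$, such that $H'=G'\cap H$ has finite index in $H$, and a homomorphism $\rho$ from $G'$ onto a non-abelian free group that is still onto on $H'$. This suffices: lift a basis of the image of $G'$ in $Q$ to $\ker\rho$, and compose $\rho$ with an epimorphism to $F_2$.

In case (2), a finite index subgroup $Q_1\leq Q$ normalizes $H'$ and acts trivially on $T/H'$. Take $G'=H'\rtimes Q_1$. Then $T/G'=T/H'$, and we let $\rho$ be the natural map to the fundamental group of this graph.

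In case (3), Theorems~\ref{thm-schottky} and \ref{thm-cub} give a hyperbolic virtually special subgroup $\G'=H\rtimes F_2$ of $G$. Let $J\leq H$ be free of rank two and of infinite index. It is quasiconvex in $\G'$. By Haglund-Wise \cite[Sections 6, 7]{hw}, some finite index subgroup $G'\leq\G'$ retracts onto $J\cap G'$. Let $\rho$ be this retraction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-ifq}]
We may assume that $Q$ is finitely generated. By Lemma~\ref{lem-criteria}(1), we may also assume that $Q\leq\Out(H)$.

\smallskip
\noindent{\bf Case 1: $H$ is a surface group.}
We may assume that $Q$ preserves orientation. By Ivanov \cite{ivanov}, either $Q$ contains two independent pseudo-Anosov classes, or a finite index subgroup fixes an essential simple closed curve $\sigma$. In the first case apply Lemma~\ref{lem-criteria}(3).

In the second case, pass to that subgroup. Then $G$ acts on the tree dual to the elevations of $\sigma$, which we subdivide to remove inversions. If $\sigma$ is non-separating, take a map $H\to\Z/2$ that kills $\sigma$ and is onto on $\pi_1(S\setminus\sigma)$. If $\sigma$ separates, take a map $H\to\Z/3$ that is onto on both components of $S\setminus\sigma$. The quotient of the tree by the kernel has rank two, so Lemma~\ref{lem-criteria}(2) applies.

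\smallskip
\noindent{\bf Case 2: $H$ is free of rank $n$.}
We induct on $n\geq2$. By Handel-Mosher \cite[Theorem A]{hm}, $Q$ contains a fully irreducible element or virtually fixes the conjugacy class of a proper nontrivial free factor. By Uyanik \cite{uyanik}, a subgroup containing a fully irreducible element either contains an atoroidal one, or lies in the extended mapping class group of a compact surface with one boundary component. When $n=2$, all of $\Out(H)$ is such a mapping class group. This leaves three possibilities.

Suppose that $Q$ contains an atoroidal fully irreducible element. The stabilizers of its laminations are virtually cyclic \cite{bfh}, so one of its conjugates in $Q$ is independent of it. Apply Lemma~\ref{lem-criteria}(3).

Suppose that $Q$ comes from a surface with boundary word $w$. Then $Q$ acts on $H/\langle\!\langle w^2\rangle\!\rangle$, the fundamental group of a closed 2-orbifold of Euler characteristic $\frac32-n<0$. This group has a characteristic finite index subgroup that is a closed orientable hyperbolic surface group. Apply Case 1.

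Suppose finally that $Q$ virtually fixes the conjugacy class of a proper nontrivial free factor $A$, and pass to the stabilizer. If $A$ has corank at least two, apply the inductive hypothesis to $H/\langle\!\langle A\rangle\!\rangle$. Otherwise $H=A*\langle x\rangle$. An automorphism preserving $A$ sends $x$ to $ux^{\pm1}v$ with $u,v\in A$ \cite[Section 3.2]{bfh-tits}. So $G$ acts on the Bass-Serre tree of the HNN splitting of $H$ with vertex group $A$. Let $H'$ be the kernel of a map $H\to\Z/2$ that is onto on $A$. Its quotient graph has one vertex and two loops. After subdividing, Lemma~\ref{lem-criteria}(2) applies.
\end{proof}

\section{The membership problem}\label{sec-membership}

\subsection{A finitely generated equalizer}
An invariant free quotient gives a map onto a product of free groups. Its kernel need not be finitely generated, so we cannot simply pull back Mihailova's subgroup. We get around this by choosing a free quotient of the fiber that varies very slowly compared with the monodromy.

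\begin{prop}\label{prop-equalizer}
Let $H$ be finitely generated, and let $\rho:H\to F_2$ be an epimorphism invariant under an action of a non-abelian free group $Q$. Let $F$ be free on $a_1,\dots,a_k$. Then there exist a finitely generated $Q_0\leq Q$, a $Q$-invariant finite index subgroup $H_0\leq H$, a $Q$-invariant epimorphism $\pi:H_0\to F$, and an epimorphism $\theta:Q_0\to F$, such that
\[
M_0=\{hq\in H_0\rtimes Q_0:\ \pi(h)=\theta(q)\}
\]
is finitely generated.
\end{prop}

\begin{proof}
Choose elements $t_u$ that freely generate a subgroup $Q_0\leq Q$, one for each reduced word $u\in F$ of length one or two. Put $\theta(t_u)=u$. Write $F_2=\langle x,y\rangle$, and fix a finite symmetric generating set $\mathcal{A}$ of $H$ containing preimages of $x$ and $y$. For $g\in\mathcal{A}$, write $t_u^{-1}gt_u$ as a word $w_{u,g}$ in $\mathcal{A}$. Apply $\rho$ letter by letter to each $g$ and each $w_{u,g}$, and let $l$ bound the lengths of the resulting words in $x,y$.

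\smallskip
\noindent{\bf A slowly varying quotient:}
Let $F_2$ act on the right on $V=\Z/k\times\Z/(2l+1)$ as follows. The element $y$ adds 1 to the second coordinate. The element $x$ sends $(i,0)$ to $(i+1,0)$ and fixes all other points. In the Schreier graph, mark the $y$-edge from $(i,l)$ to $(i,l+1)$ with $a_i$, and leave the other edges unmarked. The unmarked edges form a connected spanning subgraph.

Let $\lambda(v,w)\in F$ be the product of the marks, with signs, along the path from $v$ spelled by $w$. A path of length at most $l$ meets at most one marked edge, and crosses it in alternating directions. Hence
\begin{equation}\label{eq-slow}
|\lambda(v,w)|\leq1\quad\text{whenever }|w|\leq l.
\end{equation}
Fix $v_0\in V$. Let $H_0$ be its stabilizer for the action of $H$ through $\rho$, and put $\pi(h)=\lambda(v_0,\rho(h))$. Then $\pi:H_0\to F$ is onto, and both $H_0$ and $\pi$ are $Q$-invariant.

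The formulas
\[
(p,v)\cdot h=\big(p\,\lambda(v,\rho(h)),\ v\rho(h)\big),\qquad (p,v)\cdot q=\big(\theta(q)^{-1}p,\ v\big)
\]
define a transitive right action of $H\rtimes Q_0$ on $F\times V$, which factors through $F_2\times Q_0$. The stabilizer of $z_0=(1,v_0)$ is $M_0$.

\smallskip
\noindent{\bf Finite generation:}
Consider the Schreier graph of this action for the generators $\mathcal{A}\cup\{t_u\}$. Call the $\mathcal{A}$-edges \emph{horizontal}, and call $|p|$ the \emph{height} of $(p,v)$. Choose a spanning tree of horizontal edges in which the path from $z_0$ to $(p,v)$ only visits vertices whose first coordinate is a prefix of $p$. This is possible because each $\{p\}\times V$ is connected by horizontal edges.

Closing up in this tree associates an element of $M_0$ to every edge path. Let $M_1\leq M_0$ be generated by the elements associated to the horizontal edges with both ends of height at most 3, and to the $t_u$-edges starting at $z_0$. Call a path \emph{good} if its element lies in $M_1$. It suffices to show that all edges are good.

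Let $e$ be a horizontal edge labelled $g$, from $z=(p,v)$ to $z'$. The relation $gt_u=t_uw_{u,g}$ gives a square. Its sides are $e$, the $t_u$-edges starting at $z$ and $z'$, and a horizontal path $e^u$ starting at $(u^{-1}p,v)$. If three sides are good, so is the fourth. By \eqref{eq-slow}, the vertices of $e^u$ have height at most $|u^{-1}p|+1$.

Assume that all horizontal edges of height at most $r$ are good, where $r\geq3$. Let $e$ join $(p,v)$ to $(p',v')$, with $\max(|p|,|p'|)=r+1$. By \eqref{eq-slow}, $p$ and $p'$ have the same prefix $u$ of length two. Every prefix $p''$ of $p$ or $p'$ satisfies $|u^{-1}p''|\leq r-1$. So $e_1^u$ is good whenever $e_1$ is $e$, or is an edge on the tree path from $z_0$ to an end of $e$. Tree edges are good, and so is the $t_u$-edge at $z_0$. Moving square by square along the two tree paths, we see that the $t_u$-edges at both ends of $e$ are good. Hence $e$ is good.

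By induction all horizontal edges are good. The same squares then show that all $t_u$-edges are good. So $M_0=M_1$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-main}}\label{sec-mainproof}
We first reduce to free and surface fibers.

\begin{lemma}\label{lem-jsj}
A non-elementary torsion-free hyperbolic group $H$ has a subgroup $A$ whose conjugacy class has finite $\Out(H)$-orbit, and which is a finitely generated non-abelian free group or a closed orientable hyperbolic surface group.
\end{lemma}

\begin{proof}
If $H$ is free, take $A=H$. Otherwise $H$ has a one-ended Grushko factor, whose conjugacy class has finite orbit. So we may assume that $H$ is one-ended. If it is a surface group, take a characteristic orientable subgroup of finite index.

In the remaining case, the canonical cyclic JSJ splitting \cite{bowditch} has a non-elementary vertex group, and its conjugacy class has finite orbit. If it is a surface vertex group, it is free, and we take it for $A$. If it is rigid, a finite index subgroup of $\Out(H)$ acts on it by conjugations \cite{levitt}. Then any rank two free subgroup of it will do.
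\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Take $A$ as in Lemma~\ref{lem-jsj}. Its normalizer in $G$ maps onto a finite index subgroup of $Q$. So $G$ contains a subgroup $A\rtimes F_2$, which has an invariant free quotient by Theorem~\ref{thm-ifq}. Write $P=\langle a_1,\dots,a_k\mid r_1,\dots,r_m\rangle$ and apply Proposition~\ref{prop-equalizer}. The group $G_0=H_0\rtimes Q_0\leq G$ is finitely generated, and $hq\mapsto(\pi(h),\theta(q))$ maps it onto $F\times F$, hence onto $P\times P$. Let $M$ be the preimage of the diagonal.

The subgroup $M_0$ contains the kernel of $G_0\to F\times F$ and maps onto the diagonal of $F\times F$. The image of $M$ in $F\times F$ is generated by this diagonal and the elements $(r_i,1)$. So $M$ is generated by $M_0$ and one $\pi$-preimage of each $r_i$. In particular it is finitely generated.

Now let $P$ have undecidable word problem. Choose $\tilde a_i\in H_0$ with $\pi(\tilde a_i)=a_i$. A word $w(a_1,\dots,a_k)$ is trivial in $P$ if and only if $w(\tilde a_1,\dots,\tilde a_k)\in M$. So membership in $M$ is undecidable. If $M$ were separable in $G$, the diagonal would be separable in $P\times P$, and $P$ would be residually finite. But finitely presented residually finite groups have decidable word problem.
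\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-bundles}]
Over a graph of rank at most one, $\pi_1(E)$ is a 3-manifold group, and \cite{fw} applies. In all other cases the base is aspherical and its fundamental group contains $F_2$, so Theorem~\ref{thm-main} applies.
\end{proof}

\subsection{Examples}
Each of the following groups has a finitely generated subgroup with undecidable membership problem, and fails to be subgroup separable.

\begin{eg}
The hyperbolic surface-by-free groups of \cite{mosher,fm,mms} and the hyperbolic free-by-free groups of \cite{bfh,dt-hyp}, whenever the quotient is non-abelian. These contain no $\Z\oplus\Z$.
\end{eg}

\begin{eg}
The fundamental groups of all Kodaira fibrations, and of the atoroidal surface bundles of Kent-Leininger \cite{kl}.
\end{eg}

\begin{eg}
The fundamental group of a drilled surface bundle in the sense of \cite{mjnag}, provided that some undrilled component of the base has rank at least two. The subbundle over that component is $\pi_1$-injective.
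\end{eg}

\subsection{Questions}
Our argument gives a finite generating set for $M$ but no control on its relations.

\begin{qn}
Does every group $G$ as in Question~\ref{qn-main} have a finitely presented subgroup with undecidable membership problem?
\end{qn}

\end{document}
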